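\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}
\DeclareMathOperator*{\argmin}{argmin}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\bX}{\mathbb X}
\newcommand{\bY}{\mathbb Y}
\newcommand{\cC}{\mathcal C}
\newcommand{\op}{\mathrm{op}}
\newcommand{\inr}[1]{\langle #1\rangle}

\title{On the benign overfitting of minimum norm interpolators,\\ for every norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the interpolator of smallest norm in linear regression with $n$ Gaussian observations in dimension $p$, where the norm, the covariance and the signal are arbitrary. We show that its prediction error is negligible compared with the noise if and only if a bias term is negligible and an effective rank is much larger than $n$. Equivalently, the error is negligible as soon as it is so on each deterministic subspace of dimension $n$. We deduce that every norm on $\R^p$ admits a covariance under which fitting the noise is harmless whenever $1\ll n\ll p$. For all symmetric norms and all unitarily invariant matrix norms, this covariance is the identity. No uniform convexity or cotype is required. The proofs rest on a dimension-free noise sensitivity inequality for gradients of convex functions.
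\end{abstract}

\section{Introduction}

Suppose that a signal $\beta^*\in\R^p$ is observed through
\[
\bY=\bX\beta^*+\xi\enspace,
\]
where the rows $X_1^T,\ldots,X_n^T$ of $\bX$ are independent $\mathcal N(0,\Sigma)$ vectors and $\Sigma$ has rank greater than $n$. The noise $\xi\in\R^n$ is any fixed non-zero vector, and $\sigma=\|\xi\|_2/\sqrt n$ is its level. Random noise independent of $\bX$ is covered by conditioning. Given a norm $\|\cdot\|$ on $\R^p$, a minimum norm interpolator and its prediction error are
\begin{equation}\label{eq:def}
\hat\beta\in\argmin\{\|\beta\|:\ \bX\beta=\bY\}\enspace,\qquad \hat r=\|\Sigma^{1/2}(\hat\beta-\beta^*)\|_2\enspace.
\end{equation}
Along a sequence of such problems, overfitting is called \emph{benign} if $\hat r/\sigma\to0$ in probability.

For the Euclidean norm, this phenomenon is well understood. Bartlett, Long, Lugosi and Tsigler \cite{BLLT} showed that the cost of fitting the noise is governed by effective ranks of $\Sigma$. Chinot and Lerasle \cite{CL} bounded $\hat r$ for noise that may depend on $\bX$, and gave conditions on the spectrum under which $\hat r$ is of order $\sigma$. Matching bounds and sharp formulas are found in \cite{TB,LS,HMRT,CM}. These works rely on the fact that $\hat\beta$ is linear in $\bY$.

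Other norms arise as the implicit bias of other algorithms, and much less is known about them. The robustness bounds of \cite{CL} were carried over to general norms in \cite{CLG}. Koehler, Zhou, Sutherland and Srebro \cite{KZSS} gave sufficient conditions for benign overfitting that apply to any norm. These conditions are not necessary: for the $\ell_1$ norm and $\Sigma=I$ they require $\log p\gg n$, while the squared error is in fact of order $\sigma^2/\log(p/n)$ \cite{WDY}. The $\ell_q$ norms are treated in \cite{DRSY}. Recent papers obtain sufficient conditions for non-Gaussian designs, from $2$-uniform convexity \cite{KB} or from estimates of Dvoretzky--Milman type \cite{BS,ALSS}. Kur and Pathak \cite{KP} control the shrinkage of the signal for norms in isotropic position, and note that bounding the orthogonal bias calls for more structure, such as uniform convexity or cotype $2$.

This leaves two basic questions. What replaces the effective rank for a general norm? Are some norms bad for interpolation, however large the dimension? We answer both. The answer to the second one is the following.
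\begin{center}
\textbf{In suitable coordinates, every norm fits noise harmlessly once $p\gg n$.}
\end{center}
More precisely, our results are these.
\begin{itemize}
\item To any norm, covariance and signal we attach a matrix $0\preceq H\preceq I$ of trace $n$, with effective rank $R=(\Tr H)^2/\Tr(H^2)$, and a bias $B$. Overfitting is benign if and only if $B/\sigma\to0$ and $R/n\to\infty$. When it is not benign, the error is already visible on a deterministic subspace of dimension $n$.
\item For every norm there is a covariance, the same for all $n<p$, under which the noise contributes at most a constant times $\sigma^2/\log^{1/4}(p/n)$ to $\hat r^2$ when $p/n$ is large, up to fluctuations that vanish as $n$ grows. By the $\ell_1$ example, a bound valid for all norms can be no better than logarithmic.
\end{itemize}

Gordon's comparison theorem, used in a familiar way \cite{Gordon,TOH,MM}, reduces the problem to the projection of a standard Gaussian vector $g$ on a convex cone. The difficulty is to bound the variance of this projection with no information on the cone. This is the main technical contribution. We prove that every function $\phi$ with $0\preceq\nabla^2\phi\preceq I$ and mean Hessian $H=\E\nabla^2\phi(g)\ne0$ satisfies
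\begin{equation}\label{eq:key}
\Tr(H^2)\le\Var(\nabla\phi(g))\le\frac{c\,\Tr H}{\log^{1/4}\big(e\Tr H/\Tr(H^2)\big)}\enspace.
\end{equation}
The Poincar\'e inequality only gives the upper bound $\Tr H$. Inequality \eqref{eq:key} says that the variance is small compared with $\Tr H$ exactly when the linear part of $\nabla\phi$ is. It is a basis-free relative of Talagrand's $L_1$--$L_2$ inequality \cite{Tal} and of the Benjamini--Kalai--Schramm theorem \cite{BKS,KMS}. Those results come from hypercontractivity, which does not seem to help here: the positive matrix field $gg^T/\|g\|_2^2$ has the small mean $I/p$, yet it is essentially of degree two. We use instead the symmetry of the higher derivatives of $\phi$.

Section~\ref{sec:main} states the results and gives examples. Section~\ref{sec:proofs} contains the proofs. The classical facts that we use are listed in the appendix.

\paragraph{Notations.}
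The dual of $\|\cdot\|$ is $\|\cdot\|_*$. The Euclidean norm of a vector or a tensor is $\|\cdot\|_2$. The operator norm and the Schatten norms of a matrix are $\|\cdot\|_{\op}$ and $\|\cdot\|_{S_q}$. For a random vector, $\Var(y)=\E\|y-\E y\|_2^2$. Throughout, $g\sim\mathcal N(0,I_p)$. The letters $c,c_1,c_2,\ldots$ stand for positive absolute constants, not necessarily the same at each occurrence.

\section{Main results}\label{sec:main}

We first define the quantities that determine the error. For $b\ge0$, let
\[
T_b=\{\Sigma^{1/2}(\beta-\beta^*):\|\beta\|\le b\}\enspace,\qquad
\cC_b=\{a(\sigma,t):a\ge0,\ t\in T_b\}\subset\R\times\R^p\enspace,
\]
and let $\cC_\infty=\R_+\times\mathrm{range}(\Sigma)$. For a closed convex cone $\cC\subset\R\times\R^p$, let $\Pi_{\cC}$ be the Euclidean projection of $(0,g)$ on $\cC$, and put $\delta(\cC)=\E\|\Pi_{\cC}\|_2^2$. This is a slight variant of the statistical dimension of \cite{ALMT}. We have
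\begin{equation}\label{eq:delta}
\delta(\cC_b)=\E\max_{t\in T_b}\frac{\inr{g,t}_+^2}{\sigma^2+\|t\|_2^2}\enspace.
\end{equation}
This function of $b$ is continuous and non-decreasing. It is at most $1/2$ at $b=0$, and it tends to $\delta(\cC_\infty)=\mathrm{rank}(\Sigma)>n$. Let $b^*$ be the smallest solution of $\delta(\cC_b)=n$, and write $\Pi_{\cC_{b^*}}=(s,y)\in\R_+\times\R^p$. Define
\[
H=\E[yg^T]\enspace,\qquad R=\frac{n^2}{\Tr(H^2)}\enspace,\qquad B=\sigma\frac{\|\E y\|_2}{\E s}\enspace,\qquad v=\frac{\Var(y)}{n}\enspace.
\]
We show in Section~\ref{sec:var} that $H$ is symmetric, $0\preceq H\preceq I$ and $\Tr H=n$. Hence $n\le R\le p$.

A subscript $0$ marks the same objects computed with $\beta^*=0$. In that case the cone is $\{(a,\Sigma^{1/2}\beta):a\ge\sigma\|\beta\|/b\}$, so that
\begin{equation}\label{eq:ridge}
y_0=\Sigma^{1/2}\tilde\beta\enspace,\qquad\tilde\beta\in\argmin_{\beta}\big\{\|g-\Sigma^{1/2}\beta\|_2^2+\lambda\|\beta\|^2\big\}\enspace,
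\end{equation}
where $\lambda=(\sigma/b_0^*)^2$ is fixed by the condition $\Tr H_0=n$. Thus $H_0$ is the mean Jacobian of a ridge estimator, for the norm $\|\cdot\|$, with $n$ degrees of freedom. It depends only on the norm, on $\Sigma$ and on $n$. As in \cite{KZSS}, the size of the signal is measured by a ratio of the form
\[
\zeta=\frac{\|\beta^*\|\,(\E\|X_1\|_*^2)^{1/2}}{\sigma\sqrt n}\enspace.
\]

\begin{Theorem}\label{thm:main}
For every norm, covariance, signal and noise vector,
\begin{equation}\label{eq:v}
\frac nR\le v\le\frac{c}{\log^{1/4}(eR/n)}\enspace.
\end{equation}
Moreover, for any $\varepsilon\in(0,1)$, with probability at least $1-c_1e^{-c_2n\varepsilon^4}$, every solution of \eqref{eq:def} satisfies
\begin{equation}\label{eq:pred}
\bigg|\frac{\hat r}{\sqrt{\sigma^2+\hat r^2}}-\sqrt{\frac{B^2+v\sigma^2}{B^2+\sigma^2}}\bigg|\le\varepsilon
\qquad\text{and}\qquad
\bigg|\frac{\hat r}{\sqrt{\sigma^2+\hat r^2}}-\sqrt{v_0}\bigg|\le\varepsilon+6\sqrt\zeta\enspace.
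\end{equation}
\end{Theorem}

The proof occupies Sections~\ref{sec:var} and~\ref{sec:pred}. When $\hat r/\sigma$ is bounded, the first estimate in \eqref{eq:pred} reads $\sigma^2+\hat r^2\approx(\sigma^2+B^2)/(1-v)$. For the Euclidean norm, \eqref{eq:ridge} is linear in $g$, and
\[
H_0=\Sigma(\Sigma+\lambda I)^{-1}\enspace,\qquad v_0=\frac n{R_0}=\frac1n\Tr\big[\Sigma^2(\Sigma+\lambda I)^{-2}\big]\enspace.
\]
We then recover the variance $\sigma^2v_0/(1-v_0)$ of \cite{HMRT,CM}. For other norms $v$ can be much larger than $n/R$. The content of \eqref{eq:v} is that the two still vanish together. This gives the following criterion.

\begin{Corollary}\label{cor:iff}
Let $n\to\infty$, with $p$, $\|\cdot\|$, $\Sigma$, $\beta^*$ and $\xi$ depending on $n$ in any way. The following are equivalent.
\begin{enumerate}
\item[(i)] $\hat r/\sigma\to0$ in probability.
\item[(ii)] $B/\sigma\to0$ and $R/n\to\infty$.
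\item[(iii)] $\|P_n\Sigma^{1/2}(\hat\beta-\beta^*)\|_2/\sigma\to0$ in probability, for every deterministic sequence of orthogonal projections $P_n$ of rank at most $n$.
\end{enumerate}
If $\zeta\to0$, they are also equivalent to $R_0/n\to\infty$.
\end{Corollary}

Since $R\le p$, benign overfitting requires $p/n\to\infty$, as was already known \cite{MVSS}. The next theorem shows that the geometry of the norm creates no further obstacle to fitting the noise. In the language of convex geometry, choosing $\Sigma$ amounts to choosing a position of the unit ball.

\begin{Theorem}\label{thm:position}
For every norm on $\R^p$ there is a positive definite matrix $\Sigma$, depending only on the norm, such that $v_0\le c/\log^{1/4}(ep/n)$ for all $n<p$. Consequently, for all $\beta^*$, $\xi$ and $\varepsilon\in(0,1)$, with probability at least $1-c_1e^{-c_2n\varepsilon^4}$, every solution of \eqref{eq:def} satisfies
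\[
\hat r^2\wedge\sigma^2\le c_3\,\sigma^2\bigg(\frac1{\log^{1/4}(ep/n)}+\zeta+\varepsilon^2\bigg)\enspace.
\]
\end{Theorem}

Theorem~\ref{thm:position} is proved in Section~\ref{sec:position}. Unlike $v_0$, the effective rank $R_0$ can often be bounded by symmetry alone.

\begin{Corollary}\label{cor:sym}
Suppose that a group of orthogonal matrices preserves $\|\cdot\|$ and commutes with $\Sigma$. Suppose that its invariant subspaces of dimension less than $D$ all lie in one subspace of dimension $k$. Then
\[
\frac n{R_0}\le\frac kn+\frac nD\enspace.
\]
In particular, overfitting is benign when $k\ll n\ll D$ and $\zeta\to0$. If the orthogonal isometries of the norm act irreducibly, Theorem~\ref{thm:position} holds with $\Sigma=I$.
\end{Corollary}

Both corollaries are proved in Section~\ref{sec:cor}. Here are three applications.
\begin{enumerate}
\item Let $\Sigma=I$, and let the norm be invariant under permutations and sign changes of the coordinates. If $\zeta\to0$, overfitting is benign if and only if $p/n\to\infty$. The same holds for any unitarily invariant norm on matrices, and for the nuclear norm of tensors.
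\item For the nuclear norm on $d\times d$ matrices and $\Sigma=I$, we have $\E\|X_1\|_*^2\le cd$. Overfitting is therefore benign throughout the range $1+d\|\beta^*\|^2/\sigma^2\ll n\ll d^2$.
\item Let $\Sigma=\Sigma_1\oplus a I_{p-k}$, with $\Sigma_1$ any $k\times k$ covariance. Take any norm that is invariant under permutations and sign changes of the last $p-k$ coordinates. Overfitting is benign when $k\ll n\ll p$ and $\zeta\to0$. For the $\ell_q$ norm with $1<q<2$, the bound of \cite{BS}, which allows sub-Gaussian designs, requires $n\ll p^{2-2/q}$.
\end{enumerate}

We do not claim that the exponent $1/4$ is optimal. The proof gives any exponent below $1/3$. No exponent above $1$ is possible in Theorem~\ref{thm:main}, by the $\ell_1$ result of \cite{WDY}. Our results are limited to Gaussian designs.

\section{Proofs of the main results}\label{sec:proofs}

Section~\ref{sec:var} establishes \eqref{eq:v}, and Section~\ref{sec:pred} establishes \eqref{eq:pred}. The two are independent of each other. Both use the elementary relations
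\begin{equation}\label{eq:cone}
\inr{(0,g),\Pi_\cC}=\|\Pi_\cC\|_2^2\enspace,\qquad\inr{(0,g),u}\le\inr{\Pi_\cC,u}\quad\text{for all }u\in\cC\enspace.
\end{equation}

\subsection{Proof of the variance bound of Theorem~\ref{thm:main}}\label{sec:var}

\begin{Theorem}\label{thm:hess}
Let $\phi:\R^p\to\R$ be convex, with a non-constant $1$-Lipschitz gradient. Put $H=\E\nabla^2\phi(g)$, $N=\Tr H$ and $\alpha=\Tr(H^2)/N\in(0,1]$. Then
\[
\alpha N\le\Var(\nabla\phi(g))\le\frac{cN}{\log^{1/4}(e/\alpha)}\enspace.
\]
\end{Theorem}

To deduce \eqref{eq:v}, take $\phi(g)=\max_{u\in\cC_{b^*}}\{\inr{(0,g),u}-\|u\|_2^2/2\}$. It is convex, and its gradient is the $1$-Lipschitz map $g\mapsto y$. Integration by parts gives $\E\nabla^2\phi=\E[yg^T]$, so the two definitions of $H$ agree. By \eqref{eq:cone}, $N=\E\inr{g,y}=\delta(\cC_{b^*})=n$. Hence $\alpha=n/R$, and \eqref{eq:v} follows.

We turn to Theorem~\ref{thm:hess}. The Hessian $J=\nabla^2\phi$ exists almost everywhere, and $0\preceq J\preceq I$. For $k\ge2$, let $w_k=\|\E\nabla^k\phi\|_2^2/(k-2)!$, with derivatives in the sense of distributions. The Hermite expansions of $J$ and of $\nabla\phi$ (Proposition~\ref{prop:gauss}) give
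\begin{equation}\label{eq:hermite}
\sum_{k\ge2}w_k=\E\Tr(J^2)\le N\enspace,\qquad\Var(\nabla\phi)=\sum_{k\ge2}\frac{w_k}{k-1}\enspace.
\end{equation}
The term $w_2=\alpha N$ gives the lower bound. For the upper bound we may assume that $L=\log(1/\alpha)\ge5$, and we have to show that $w_k$ is small for small $k$.

Fix $k\ge3$ and put $m=k-2$. Let $g_3,\ldots,g_k$ be independent standard Gaussian vectors in $\R^p$, and realize $g$ as $(g_3+\cdots+g_k)/\sqrt m$. By integration by parts,
\begin{equation}\label{eq:U}
U:=\E[J(g)\otimes g_3\otimes\cdots\otimes g_k]=m^{-m/2}\,\E\nabla^k\phi\enspace.
\end{equation}
Thus $U$ is a \emph{symmetric} tensor of order $k$, and $w_k=m^m\|U\|_2^2/m!\le e^m\|U\|_2^2$.

A \emph{cut} is an unordered partition of $\{1,\ldots,k\}$ into two non-empty sets $S$ and $S^c$, called its sides. For a tensor $M$ of order $k$, let $M_S$ be the matrix whose row index collects the positions in $S$ and whose column index collects the others. Its singular values depend only on the cut.

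\begin{Lemma}\label{lem:U}
The tensor $U$ has the following properties.
\begin{enumerate}
\item[(a)] $\|U\|_2^2\le N$, and $\|U_{\{i\}}\|_{S_4}^4\le\alpha N$ for every $i$.
\item[(b)] $\|U_S\|_{\op}\le1$ for every cut.
\item[(c)] Let $i\ne j$ and $\mu\ge\alpha$. Suppose that $\|M\|_2^2\le N$, and that $\|M_S\|_{\op}\le\mu$ for every cut separating $i$ from $j$. Then $\inr{U,M}\le L^kN\mu$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) The entries of $g_3\otimes\cdots\otimes g_k$ are orthonormal in $L_2$. Bessel's inequality gives $\|U_{\{1\}}^Tx\|_2^2\le\E\|Jx\|_2^2\le x^THx$ for all $x\in\R^p$. So $U_{\{1\}}U_{\{1\}}^T\preceq H$, which implies both claims by symmetry.

(b) By symmetry, assume that $1\in S$ and $2\notin S$. Let $x$ and $x'$ be unit tensors indexed by $S$ and by $S^c$. Contract each position $l\ge3$ of $x$ and $x'$ with $g_l$. This produces random vectors $z,z'\in\R^p$ with $\E\|z\|_2^2=\E\|z'\|_2^2=1$, and $x^TU_Sx'=\E\inr{z,Jz'}\le1$.

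(c) By symmetry, assume that $(i,j)=(1,2)$. Let $\mathbf M$ be the random $p\times p$ matrix obtained by contracting each position $l\ge3$ of $M$ with $g_l$. Put $q=2\lceil L\rceil$. Since $0\preceq J\preceq I$, H\"older's inequality gives
\[
\inr{U,M}=\E\inr{J,\mathbf M}\le N^{1-1/q}\big(\E\|\mathbf M\|_{S_q}^q\big)^{1/q}\enspace.
\]
As in \cite{HP}, apply Proposition~\ref{prop:nck} to $g_k,\ldots,g_3$ in turn. Each step moves one position to the rows or to the columns. Therefore
\[
\E\|\mathbf M\|_{S_q}^q\le q^{qm/2}\sum_{S:\,1\in S,\ 2\notin S}\|M_S\|_{S_q}^q\le q^{qm/2}\,2^m\mu^{q-2}N\enspace.
\]
Hence $\inr{U,M}\le(2q)^{m/2}N\mu^{1-2/q}$. To conclude, note that $2q\le L^2$ and $\mu^{-2/q}\le e^{2L/q}\le e$.
\end{proof}

Part (a) controls only the cuts with a singleton side, whereas (c) needs a bound on all the cuts that separate a pair. The next two lemmas bridge this gap. The strategy is suggested by the existence of pendant pairs for symmetric submodular functions \cite{Que}. Lemma~\ref{lem:cross} is closely related to the operator form of weak monotonicity of entropy in \cite{LKH}.

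\begin{Lemma}\label{lem:cross}
Let $A,B,C,D$ partition $\{1,\ldots,k\}$ into non-empty sets, and put $S=A\cup B$. If two tensors $M,V$ and a matrix $Q$ satisfy $M_S=V_SQV_S$, then
\[
\|M_{B\cup C}\|_{\op}\le\|V_B\|_{\op}\|Q\|_{\op}\|V_D\|_{\op}\enspace.
\]
\end{Lemma}

\begin{proof}
Let $a,b,c,d,e,f$ be multi-indices over $A,B,C,D,S^c,S$ respectively. For unit tensors $x=(x_{bc})$ and $x'=(x'_{ad})$,
\[
\sum_{a,b,c,d}M_{abcd}\,x_{bc}x'_{ad}=\sum_{a,c}\sum_{e,f}\Big(\sum_bV_{ab,e}\,x_{bc}\Big)Q_{ef}\Big(\sum_dV_{f,cd}\,x'_{ad}\Big)\enspace.
\]
The first bracket, as an array in $(a,c,e)$, has Euclidean norm at most $\|V_B\|_{\op}$. The second, as an array in $(a,c,f)$, has Euclidean norm at most $\|V_D\|_{\op}$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\begin{Lemma}\label{lem:level}
With $\eta=\alpha^{1/k^2}$, we have $\|U\|_2^2\le2(2L)^k\eta N$.
\end{Lemma}

\begin{proof}
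By Lemma~\ref{lem:U}(a), we may assume that $2^k\eta\le1$. Represent each cut by one side $S$ with $|S|\le k/2$. For $1\le j\le k/2$, put $\theta_j=\alpha^{1/(4j)}$. These thresholds satisfy
\begin{equation}\label{eq:theta}
\theta_j\le\eta\enspace,\qquad\eta\theta_j\ge\alpha\enspace,\qquad\theta_i\le\eta\theta_j\ \text{ if }i<j\enspace,\qquad\theta_i\le\theta_j^2\ \text{ if }i\le j/2\enspace.
\end{equation}
Let $V$ be the Euclidean projection of $U$ on the convex set
\[
\{M:\ \|M_S\|_{\op}\le\theta_{|S|}\text{ for every cut }S\}\enspace.
\]
Then $\|V\|_2^2\le\|U\|_2^2\le N$. This set is an intersection of balls that have $0$ as an interior point, so its normal cone at $V$ is the sum of their normal cones \cite[Corollary~23.8.1]{Roc}. Therefore
\[
U=V+\sum_SW^S\enspace,\qquad\inr{W^S,V}=\theta_{|S|}\,\omega_S\enspace,\qquad\text{where }\omega_S=\|(W^S)_S\|_{S_1}\enspace.
\]
Put $\Omega=\sum_S\omega_S$. Lemma~\ref{lem:U}(b), together with Lemma~\ref{lem:U}(c) applied to $V$, gives
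\begin{equation}\label{eq:UOmega}
\|U\|_2^2=\inr{U,V}+\sum_S\inr{U,W^S}\le L^kN\eta+\Omega\enspace.
\end{equation}
It remains to bound each $\omega_S$.

\medskip\noindent 1) \emph{A test tensor.}
Fix $S$ and write $\theta=\theta_{|S|}$. Take a singular value decomposition $(W^S)_S=\sum_{l\le r}\lambda_lu_lv_l^T$ with all $\lambda_l>0$. Since $\|V_S\|_{\op}\le\theta$, the identity $\inr{W^S,V}=\theta\omega_S$ forces $V_Sv_l=\theta u_l$ and $V_S^Tu_l=\theta v_l$. Define the tensor $M$ by $M_S=\theta\sum_lu_lv_l^T$. Then
\begin{equation}\label{eq:M}
M_S=PV_S=V_SP'=V_SQV_S\enspace,
\end{equation}
where $P=\sum_lu_lu_l^T$, $P'=\sum_lv_lv_l^T$ and $Q=\theta^{-1}\sum_lv_lu_l^T$. In particular $\|M\|_2^2\le N$. Also $\inr{V,M}=r\theta^2$ and $\inr{W^S,M}=\theta\omega_S$.

By \eqref{eq:M}, $M$ is obtained from $V$ by letting a positive semi-definite matrix act on one side of the cut, and either side can be used. The same is true of $W^S$, with the matrices $\sum_l(\lambda_l/\theta)u_lu_l^T$ and $\sum_l(\lambda_l/\theta)v_lv_l^T$. It is likewise true of every $W^{S'}$ with respect to its own cut.

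Say that two cuts \emph{cross} if each side of one meets each side of the other. If $S'$ does not cross $S$, some side of $S'$ is disjoint from some side of $S$. Positive matrices acting on disjoint sets of positions commute, so their product is positive. Hence $\inr{W^{S'},M}\ge0$ in that case. It follows that
\begin{equation}\label{eq:test}
r\theta^2+\theta\omega_S\le\inr{U,M}+\sum_{S'\text{ crossing }S}\omega_{S'}\|M_{S'}\|_{\op}\enspace.
\end{equation}

\medskip\noindent 2) \emph{The case $|S|=1$.}
No cut crosses $S$. Let $\tau_1\ge\tau_2\ge\cdots$ be the singular values of $U_S$. By von Neumann's trace inequality, $\inr{U,M}\le\theta\sum_{l\le r}\tau_l$. By \eqref{eq:test} and Lemma~\ref{lem:U}(a),
\[
\omega_S\le\sum_l(\tau_l-\theta_1)_+\le\frac{\alpha N}{\theta_1^3}=\theta_1N\le\eta N\enspace.
\]

\medskip\noindent 3) \emph{The case $|S|\ge2$.}
We claim that $\|M_{S'}\|_{\op}\le\eta\theta$ for every cut $S'$ that splits $S$ into two non-empty parts.

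Suppose first that this cut does not split $S^c$. Then one of its sides is a proper subset $B$ of $S$. By \eqref{eq:M}, $M_B=V_B(I\otimes P')$, so $\|M_B\|_{\op}\le\theta_{|B|}\le\eta\theta$.

Otherwise, its sides are $B\cup C$ and $A\cup D$, where $S=A\cup B$, $S^c=C\cup D$, and the four sets are non-empty. Name the sides so that $|B|\le|S|/2$. Lemma~\ref{lem:cross} and \eqref{eq:theta} give $\|M_{S'}\|_{\op}\le\theta^2\cdot\theta^{-1}\cdot\eta$. This proves the claim.

The claim covers all the cuts that cross $S$. It also covers all the cuts that separate two fixed elements of $S$, so Lemma~\ref{lem:U}(c) gives $\inr{U,M}\le L^kN\eta\theta$. Dividing \eqref{eq:test} by $\theta$, we obtain $\omega_S\le\eta(L^kN+\Omega)$.

\medskip
There are fewer than $2^{k-1}$ cuts, so $\Omega\le2^{k-1}\eta(L^kN+\Omega)$. Since $2^k\eta\le1$, this gives $\Omega\le(2L)^k\eta N$. The lemma now follows from \eqref{eq:UOmega}.
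\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:hess}]
By \eqref{eq:U} and Lemma~\ref{lem:level}, $w_k\le(6L)^ke^{-L/k^2}N$ for $k\ge3$. The same bound is clear for $k=2$. Splitting the second sum in \eqref{eq:hermite} at $k=L^{1/4}$ gives
\[
\frac{\Var(\nabla\phi)}N\le L^{1/4}(6L)^{L^{1/4}}e^{-\sqrt L}+\frac2{L^{1/4}}\le\frac c{L^{1/4}}\enspace.\qedhere
\]
\end{proof}

\subsection{Proof of the prediction bounds in Theorem~\ref{thm:main}}\label{sec:pred}

Write $\bX=Z\Sigma^{1/2}$, where $Z$ has independent standard Gaussian entries. A vector $\beta$ interpolates exactly when $t=\Sigma^{1/2}(\beta-\beta^*)$ satisfies $Zt=\xi$. This means that $(\sigma,t)$ lies in the random subspace
\[
\mathcal K=\{(a,x)\in\R\times\R^p:\ Zx=a\xi/\sigma\}\enspace.
\]
Let $\mathbb S_+$ be the set of unit vectors $(a,x)$ with $a\ge0$. For $\mathcal D\subset\mathbb S_+$, put $w(\mathcal D)=\E\sup_{(a,x)\in\mathcal D}\inr{g,x}$.

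\begin{Lemma}\label{lem:gordon}
Let $\kappa\in(0,1)$. Each conclusion below holds with probability at least $1-c_1e^{-c_2n\kappa^2}$.
\begin{enumerate}
\item[(a)] If $\mathcal D\subset\mathbb S_+$ is compact and $w(\mathcal D)\le(1-\kappa)\sqrt n$, then $\mathcal D\cap\mathcal K=\emptyset$.
\item[(b)] If $b<\infty$ and $\delta(\cC_b)\ge(1+\kappa)n$, then some interpolator has norm at most $b$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We may assume that $n\kappa^2\ge4$. In case (b), put $\mathcal D=\cC_b\cap\mathbb S_+$. Let $h\sim\mathcal N(0,I_n)$ be independent of $g$. Apply Gaussian concentration to $\|h\|_2$, to $\inr{h,\xi}$ and to the maximum over $\mathcal D$. With the stated probability,
\[
\sup_{(a,x)\in\mathbb S_+}\Big|\big\|\|x\|_2h-a\xi/\sigma\big\|_2-\sqrt n\Big|\le\frac{\kappa\sqrt n}8\enspace,\qquad
\Big|\max_{(a,x)\in\mathcal D}\inr{g,x}-w(\mathcal D)\Big|\le\frac{\kappa\sqrt n}8\enspace.
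\]

(a) On $\mathbb S_+$, $a$ is a continuous function of $x$. So Proposition~\ref{prop:cgmt} compares $\min_{\mathcal D}\|Zx-a\xi/\sigma\|_2$ with $\min_{\mathcal D}(\|\|x\|_2h-a\xi/\sigma\|_2-\inr{g,x})_+$. On the event above, the latter is at least $3\kappa\sqrt n/4$.

(b) By the Poincar\'e inequality, $\delta(\cC_b)\le w(\mathcal D)^2+1$. Hence $w(\mathcal D)\ge(1+\kappa/4)\sqrt n$. On the event above, some $t\in T_b$ therefore satisfies $\inr{g,t}\ge\|\|t\|_2h-\xi\|_2$. Apply the second part of Proposition~\ref{prop:cgmt} to $\min_{t\in T_b}\|Zt-\xi\|_2$, and let the level decrease to $0$.
\end{proof}

We also need a stability property of projections. If $\cC\subset\cC'$ are closed convex cones, \eqref{eq:cone} gives $\inr{\Pi_{\cC'},\Pi_\cC}\ge\|\Pi_\cC\|_2^2$. Consequently
\begin{equation}\label{eq:nested}
\E\|\Pi_{\cC'}-\Pi_\cC\|_2^2\le\delta(\cC')-\delta(\cC)\enspace.
\end{equation}

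\begin{Lemma}\label{lem:compare}
Let $F:\R\times\R^p\to\R$ be $1$-Lipschitz, and let $\varepsilon\in(0,1)$. With probability at least $1-c_1e^{-c_2n\varepsilon^4}$, every solution of \eqref{eq:def} satisfies
\[
\big|F(\hat u)-\E F\big((s,y)/\sqrt n\big)\big|\le\varepsilon\enspace,\qquad\text{where}\qquad\hat u=\frac{(\sigma,\Sigma^{1/2}(\hat\beta-\beta^*))}{\sqrt{\sigma^2+\hat r^2}}\enspace.
\]
\end{Lemma}

\begin{proof}
Put $\kappa=\varepsilon^2/16$. We may assume that $n\kappa\ge1$. Choose $b\ge b^*$ with $\delta(\cC_b)=(1+\kappa)n$, and take $b=\infty$ if there is no finite solution. In both cases $\delta(\cC_b)\le(1+\kappa)n$. By Lemma~\ref{lem:gordon}(b) and the minimality of $\|\hat\beta\|$, we have $\hat u\in\cC_b$ with the required probability. For $b=\infty$ this is automatic.

Let $\mu=\E F((s,y)/\sqrt n)$ and $\mathcal D=\{u\in\cC_b\cap\mathbb S_+:|F(u)-\mu|\ge\varepsilon\}$. We may assume that $\mathcal D$ is not empty. Put $z=\Pi_{\cC_b}/\sqrt n$. By \eqref{eq:nested} and the Poincar\'e inequality,
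\[
\big(\E(F(z)-\mu)^2\big)^{1/2}\le\sqrt\kappa+n^{-1/2}\le\varepsilon/2\enspace.
\]
Since $\mathrm{dist}(z,\mathcal D)\ge\varepsilon-|F(z)-\mu|$, we get $\E\,\mathrm{dist}(z,\mathcal D)^2\ge\varepsilon^2/4=4\kappa$. For $u\in\mathcal D$, \eqref{eq:cone} gives
\[
\inr{(0,g),u}\le\sqrt n\,\inr{z,u}=\frac{\sqrt n}2\big(1+\|z\|_2^2-\|z-u\|_2^2\big)\enspace.
\]
Hence $w(\mathcal D)\le\frac{\sqrt n}2(2+\kappa-4\kappa)\le(1-\kappa)\sqrt n$. As $\hat u\in\mathcal K$, Lemma~\ref{lem:gordon}(a) shows that $\hat u\notin\mathcal D$ with the required probability.
\end{proof}

\begin{proof}[Proof of \eqref{eq:pred}]
We may assume that $n\varepsilon^4$ is large, so errors of order $n^{-1/2}$ can be absorbed in $\varepsilon$. Apply Lemma~\ref{lem:compare} to $F(a,x)=\|x\|_2$, with $\varepsilon/4$ in place of $\varepsilon$. Since $\Var(\|y\|_2)\le1$, we obtain
\begin{equation}\label{eq:sine}
\Big|\frac{\hat r}{\sqrt{\sigma^2+\hat r^2}}-\Big(\frac{\E\|y\|_2^2}n\Big)^{1/2}\Big|\le\frac\varepsilon2\enspace.
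\end{equation}
By the definitions of $b^*$, $B$ and $v$,
\[
n=\E s^2+\E\|y\|_2^2=\Var(s)+(\E s)^2(1+B^2/\sigma^2)+nv\enspace.
\]
Since $\Var(s)\le1$, the number $\E\|y\|_2^2/n$ is within $1/n$ of $(B^2+v\sigma^2)/(B^2+\sigma^2)$. This proves the first estimate.

For the second one, assume that $\zeta\le1$, as it is trivial otherwise. Let $\cC^0_b$ be the cones for $\beta^*=0$, and write $b_0=b_0^*$. Formula \eqref{eq:delta} gives $n\le b_0^2\,\E\|X_1\|_*^2/\sigma^2$, so $\|\beta^*\|\le\zeta b_0$. By the triangle inequality,
\[
\cC^0_{b_0}\subset\cC_{(1+\zeta)b_0}\subset\cC':=\cC^0_{(1+2\zeta)b_0}\enspace.
\]
The first inclusion shows that $b^*\le(1+\zeta)b_0$, so $\cC_{b^*}\subset\cC'$ as well. Again by \eqref{eq:delta}, $\delta(\cC')\le(1+2\zeta)^2n\le(1+8\zeta)n$. Two applications of \eqref{eq:nested} give
\[
\big(\E\|y-y_0\|_2^2\big)^{1/2}\le2\sqrt{8\zeta n}\le6\sqrt{\zeta n}\enspace.
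\]
Finally, $y_0$ is an odd function of $g$, so $\E\|y_0\|_2^2=nv_0$. The second estimate now follows from \eqref{eq:sine}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:position}}\label{sec:position}

We look for $\Sigma$ in the form $e^{2A}$, where $A$ is symmetric with zero trace. For $1\le n<p$, write $y_n(A)$, $\lambda_n(A)$ and $H_n(A)$ for the objects $y_0$, $\lambda$ and $H_0$ of \eqref{eq:ridge}. Thus $y_n(A)$ minimizes
\begin{equation}\label{eq:pen}
x\mapsto\|g-x\|_2^2+\lambda_n(A)\|e^{-A}x\|^2\enspace.
\end{equation}
Let $K=\{x:\|e^{-A}x\|\le1\}$. By \eqref{eq:delta}, $\lambda_n(A)$ is the root of
\[
\E\max_{x\in K}\frac{\inr{g,x}^2}{\lambda+\|x\|_2^2}=n\enspace.
\]
The left side is continuous in $(A,\lambda)$ and strictly decreasing in $\lambda$. So $\lambda_n(A)$ is continuous in $A$ and decreasing in $n$. The minimizer $y_n(A)$ is then continuous in $A$. Since $\|y_n(A)\|_2\le\|g\|_2$, so is $H_n(A)$.

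\medskip\noindent 1) \emph{Choice of the covariance.}
Let $\mathcal N$ be the set of integers $2^j<p$ with $j\ge0$. Let $(\pi_n)_{n\in\mathcal N}$ be the probability weights proportional to $\sqrt{n/p}$, so that $\pi_n\ge\frac14\sqrt{n/p}$. The formula
\[
\mathcal V(A)=\sum_{n\in\mathcal N}\pi_n\frac{H_n(A)}n-\frac Ip
\]
defines a continuous map from the space of symmetric matrices with zero trace to itself. We show that it has a zero.

Compose $A\mapsto A-\mathcal V(A)$ with the projection on the Euclidean ball of radius $\rho$ in that space. Brouwer's theorem gives a fixed point $A$. Either $\mathcal V(A)=0$, or
\begin{equation}\label{eq:boundary}
\|A\|_2=\rho\qquad\text{and}\qquad\mathcal V(A)=-\tau A\quad\text{for some }\tau>0\enspace.
\end{equation}
We rule out \eqref{eq:boundary} for large $\rho$. If $\|A\|_2=\rho$, the spectrum of $A$ has a gap $(a-\gamma,a+\gamma)$, with $2\gamma\ge\rho/p^{3/2}$ and with eigenvalues on both sides. Let $P_+$ and $P_-$ be the spectral projections above and below the gap, and let $d=\Tr P_+$. Choose $\Lambda$ such that $\Lambda^{-1}\|\cdot\|_2\le\|\cdot\|\le\Lambda\|\cdot\|_2$. Fix $n\in\mathcal N$. Comparison with $x=0$ in \eqref{eq:pen} gives $\sqrt{\lambda_n}\|e^{-A}y_n\|\le\|g\|_2$. There are two cases.
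\begin{itemize}
\item If $\sqrt{\lambda_n}\ge e^a$, this bound gives $\|P_-y_n\|_2\le\Lambda e^{-\gamma}\|g\|_2$. Hence $\Tr(P_+H_n)\ge n-p\Lambda e^{-\gamma}$.
\item If $\sqrt{\lambda_n}<e^a$, take a unit vector $u$ in the range of $P_+$. The optimality of $y_n$ gives
\[
|\inr{g-y_n,u}|\le\lambda_n\|e^{-A}y_n\|\,\|e^{-A}u\|\le\Lambda e^{-\gamma}\|g\|_2\enspace.
\]
Hence $\Tr(P_+H_n)\ge d-p\Lambda e^{-\gamma}$.
\end{itemize}
Both $n$ and $d$ lie between $1$ and $p-1$. So in either case $\Tr(P_+H_n)/n\ge d/(p-1)-p\Lambda e^{-\gamma}$, which exceeds $d/p$ when $\rho$ is large. Thus $\Tr(P_+\mathcal V(A))>0$. But $\Tr(P_+A)>0$ as well, because $A$ has zero trace. This contradicts \eqref{eq:boundary}.

Fix a zero $A$ of $\mathcal V$. All the matrices $H_n$ are positive semi-definite, so for $n\in\mathcal N$,
\[
H_n\preceq\frac n{\pi_np}I\preceq4\sqrt{n/p}\;I\enspace.
\]
Hence $n/R_0\le\min(1,4\sqrt{n/p})$. By \eqref{eq:v}, $v_0\le c/\log^{1/4}(ep/n)$ for $n\in\mathcal N$.

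\medskip\noindent 2) \emph{Other sample sizes.}
We claim that $\|y_n\|_2$ is non-decreasing in $n$. Recall that, at a minimizer of $f_1+\tau f_2$, the value of $f_1$ is non-decreasing in $\tau\ge0$ and the value of $f_2$ is non-increasing. Applied to \eqref{eq:pen}, this shows that $\tau_n=\|e^{-A}y_n\|$ is non-decreasing in $n$. Now $y_n$ is the projection of $g$ on $\tau_nK$. By Moreau's decomposition, $g-y_n$ minimizes
\[
z\mapsto\tfrac12\|g-z\|_2^2+\tau_n\max_{x\in K}\inr{z,x}\enspace.
\]
At this minimizer the first term equals $\frac12\|y_n\|_2^2$, which proves the claim.

Thus $nv_0=\E\|y_n\|_2^2$ is non-decreasing in $n$. If $n\le p/2$, there is $n'\in\mathcal N$ with $n\le n'<2n$, and the bound on $v_0$ passes from $n'$ to $n$ with a larger constant. If $n>p/2$, it follows from $v_0\le1$. The bound on $\hat r$ is then a consequence of the second estimate in \eqref{eq:pred}, since $\hat r^2\wedge\sigma^2\le2\sigma^2\hat r^2/(\sigma^2+\hat r^2)$.\qed

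\subsection{Proof of Corollaries~\ref{cor:iff} and~\ref{cor:sym}}\label{sec:cor}

\paragraph{Proof of Corollary~\ref{cor:iff}.}
Take $\varepsilon=n^{-1/5}$ in Theorem~\ref{thm:main}. By \eqref{eq:pred}, (i) holds if and only if $B/\sigma\to0$ and $v\to0$. By \eqref{eq:v}, $v\to0$ if and only if $R/n\to\infty$. So (i) and (ii) are equivalent. The statement for $\zeta\to0$ follows in the same way, from the second estimate in \eqref{eq:pred} and from \eqref{eq:v} with $\beta^*=0$.

Clearly (i) implies (iii). Conversely, assume (iii). Lemma~\ref{lem:compare} with $F(a,x)=\|P_nx\|_2$, together with the Poincar\'e inequality, gives $\E\|P_ny\|_2^2=o(n)$ for every admissible sequence $P_n$. Projecting on the line spanned by $\E y$ shows that $\|\E y\|_2^2=o(n)$.

Next, let $h_1\ge h_2\ge\cdots$ be the eigenvalues of $H$, and let $P_n$ project on the first $n$ eigenvectors. By Bessel's inequality,
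\[
\sum_{j\le n}h_j^2=\|\E[P_ny\,g^T]\|_2^2\le\E\|P_ny\|_2^2=o(n)\enspace.
\]
Hence $h_n\to0$, and $\Tr(H^2)\le o(n)+h_n\Tr H=o(n)$. By \eqref{eq:v}, $v\to0$. Therefore $\E\|y\|_2^2=\|\E y\|_2^2+nv=o(n)$, and \eqref{eq:sine} gives (i).\qed

\paragraph{Proof of Corollary~\ref{cor:sym}.}
For every matrix $O$ in the group, \eqref{eq:ridge} gives $y_0(Og)=Oy_0(g)$. Hence $H_0$ commutes with $O$, and its eigenspaces are invariant subspaces. Those of dimension less than $D$ have total dimension at most $k$, and their eigenvalues are at most $1$. On the others the eigenvalue is at most $n/D$, because $\Tr H_0=n$. Therefore $\Tr(H_0^2)\le k+n^2/D$, which is the stated inequality. In the irreducible case, take $k=0$ and $D=p$. The remaining assertions follow from Theorem~\ref{thm:main} and Corollary~\ref{cor:iff}.\qed

\appendix
\section{Supplementary material}

\subsection{Classical facts on Gaussian vectors and matrices}

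\begin{Proposition}\label{prop:gauss}
If $\E f(g)^2<\infty$, then $\E f(g)^2=\sum_{j\ge0}\|\E\nabla^jf\|_2^2/j!$, with derivatives in the sense of distributions. If $f$ is $1$-Lipschitz, then $\Var f(g)\le1$ and $\mathbb P(|f(g)-\E f(g)|\ge u)\le2e^{-u^2/2}$ for all $u>0$.
\end{Proposition}

\begin{Proposition}[Non-commutative Khintchine inequality \cite{LP,Buc}]\label{prop:nck}
Let $A_1,\ldots,A_p$ be matrices of the same size. Let $A_{\rm row}$ and $A_{\rm col}$ be the block row and the block column that they form. For independent standard Gaussian variables $\gamma_l$ and every even integer $q\ge2$,
\[
\E\Big\|\sum_l\gamma_lA_l\Big\|_{S_q}^q\le q^{q/2}\big(\|A_{\rm row}\|_{S_q}^q+\|A_{\rm col}\|_{S_q}^q\big)\enspace.
\]
\end{Proposition}

The last statement is the Gaussian min-max theorem \cite{Gordon,TOH}, with the inner maximum taken over the unit ball of $\R^n$.

\begin{Proposition}\label{prop:cgmt}
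Let $Z\in\R^{n\times p}$, $g\in\R^p$ and $h\in\R^n$ have independent standard Gaussian entries. Let $T\subset\R^p$ be compact, and let $f:T\to\R^n$ be continuous. Put
\[
\Phi=\min_{x\in T}\|Zx-f(x)\|_2\enspace,\qquad\Psi=\min_{x\in T}\Big(\big\|\|x\|_2h-f(x)\big\|_2-\inr{g,x}\Big)_+\enspace.
\]
Then $\mathbb P(\Phi<u)\le2\,\mathbb P(\Psi\le u)$ for every level $u$. If $T$ is convex and $f$ is constant, then also $\mathbb P(\Phi>u)\le2\,\mathbb P(\Psi\ge u)$.
\end{Proposition}

\begin{thebibliography}{99}\footnotesize
\bibitem{ALSS} R. Adamczak, G. Lecu\'e, Z. Shang and M. Strzelecka. Benign overfitting property of the minimum $\ell_q$-norm interpolant estimator in regression problem via feature space decomposition. arXiv:2610.24350, 2026.
\bibitem{ALMT} D. Amelunxen, M. Lotz, M. McCoy and J. Tropp. Living on the edge: phase transitions in convex programs with random data. \emph{Inf. Inference}, 2014.
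\bibitem{BLLT} P. Bartlett, P. Long, G. Lugosi and A. Tsigler. Benign overfitting in linear regression. \emph{Proc. Natl. Acad. Sci. USA}, 2020.
\bibitem{BS} D. Barzilai and O. Shamir. Benign overfitting for general norms and distributions. arXiv:2609.33675, 2026.
\bibitem{BKS} I. Benjamini, G. Kalai and O. Schramm. Noise sensitivity of Boolean functions and applications to percolation. \emph{Publ. Math. IH\'ES}, 1999.
\bibitem{Buc} A. Buchholz. Operator Khintchine inequality in non-commutative probability. \emph{Math. Ann.}, 2001.
\bibitem{CM} C. Cheng and A. Montanari. Dimension free ridge regression. \emph{Ann. Statist.}, 2024.
\bibitem{CL} G. Chinot and M. Lerasle. On the robustness of the minimum $\ell_2$ interpolator. arXiv preprint, 2020.
\bibitem{CLG} G. Chinot, M. L\"offler and S. van de Geer. On the robustness of minimum norm interpolators and regularized empirical risk minimizers. \emph{Ann. Statist.}, 2022.
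\bibitem{DRSY} K. Donhauser, N. Ruggeri, S. Stojanovic and F. Yang. Fast rates for noisy interpolation require rethinking the effects of inductive bias. \emph{ICML}, 2022.
\bibitem{Gordon} Y. Gordon. On Milman's inequality and random subspaces which escape through a mesh in $\R^n$. \emph{Geometric Aspects of Functional Analysis}, 1988.
\bibitem{HP} U. Haagerup and G. Pisier. Bounded linear operators between $C^*$-algebras. \emph{Duke Math. J.}, 1993.
\bibitem{HMRT} T. Hastie, A. Montanari, S. Rosset and R. Tibshirani. Surprises in high-dimensional ridgeless least squares interpolation. \emph{Ann. Statist.}, 2022.
\bibitem{KMS} N. Keller, E. Mossel and A. Sen. Geometric influences II: correlation inequalities and noise sensitivity. arXiv:1206.1210, 2012.
\bibitem{KZSS} F. Koehler, L. Zhou, D. Sutherland and N. Srebro. Uniform convergence of interpolators: Gaussian width, norm bounds and benign overfitting. \emph{NeurIPS}, 2021.
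\bibitem{KB} G. Kur and P. Bizeul. Minimum norm interpolation via the local theory of Banach spaces: the role of $2$-uniform convexity. arXiv:2603.28956, 2026.
\bibitem{KP} G. Kur and R. Pathak. Minimum norm interpolation via the local theory of Banach spaces: the role of Gaussianity. arXiv:2607.07694, 2026.
\bibitem{LS} G. Lecu\'e and Z. Shang. A geometrical viewpoint on the benign overfitting property of the minimum $\ell_2$-norm interpolant estimator and its universality. \emph{Probab. Theory Related Fields}, 2024.
\bibitem{LKH} T.-C. Lin, I. Kim and M.-H. Hsieh. A new operator extension of strong subadditivity of quantum entropy. \emph{Lett. Math. Phys.}, 2023.
\bibitem{LP} F. Lust-Piquard. In\'egalit\'es de Khintchine dans $C_p$ $(1<p<\infty)$. \emph{C. R. Acad. Sci. Paris}, 1986.
\bibitem{MM} L. Miolane and A. Montanari. The distribution of the Lasso: uniform control over sparse balls and adaptive parameter tuning. \emph{Ann. Statist.}, 2021.
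\bibitem{MVSS} V. Muthukumar, K. Vodrahalli, V. Subramanian and A. Sahai. Harmless interpolation of noisy data in regression. \emph{IEEE J. Sel. Areas Inf. Theory}, 2020.
\bibitem{Que} M. Queyranne. Minimizing symmetric submodular functions. \emph{Math. Programming}, 1998.
\bibitem{Roc} R. T. Rockafellar. \emph{Convex Analysis}. Princeton University Press, 1970.
\bibitem{Tal} M. Talagrand. On Russo's approximate zero-one law. \emph{Ann. Probab.}, 1994.
\bibitem{TOH} C. Thrampoulidis, S. Oymak and B. Hassibi. Regularized linear regression: a precise analysis of the estimation error. \emph{COLT}, 2015.
\bibitem{TB} A. Tsigler and P. Bartlett. Benign overfitting in ridge regression. \emph{J. Mach. Learn. Res.}, 2023.
\bibitem{WDY} G. Wang, K. Donhauser and F. Yang. Tight bounds for minimum $\ell_1$-norm interpolation of noisy data. \emph{AISTATS}, 2022.
\end{thebibliography}

\end{document}
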